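\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathcal F}

\title{A short proof that 4 vs 7 sparse undirected unweighted\\
Diameter is SETH-hard at time $n^{4/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Bonnet's theorem that, under the Strong Exponential
Time Hypothesis, every $(7/4-\varepsilon)$-approximation of \textsc{Diameter}
on sparse undirected unweighted graphs takes $n^{4/3-o(1)}$ time.
Our reduction from \textsc{4-Orthogonal Vectors} has two kinds of vertices and
two kinds of edges. A single walk gives the upper bound of~4 for all pairs of
vertices, and a count of edges gives the lower bound of~7.
The same idea yields a short proof of the $k$ vs $2k-1$ generalization by
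Dalirrooyfard, Li, and Vassilevska Williams.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \textsc{Diameter} problem, one is given a graph with $n$ vertices and
$m$ edges, and has to find the largest distance between two vertices.
All our graphs are undirected and unweighted. We call them \emph{sparse} when
$m=\tilde O(n)$, where $\tilde O(\cdot)$ hides polylogarithmic factors.
On sparse graphs, one breadth-first search gives a 2-approximation in
near-linear time, ratio $3/2$ is achieved in time
$\tilde O(n^{3/2})$~\cite{RV13,Chechik14}, and ratio $7/4$, up to a small
additive error, in time $\tilde O(n^{4/3})$~\cite{CGR16,KRQV26}.

\paragraph*{SETH lower bounds for \textsc{Diameter}}

According to the Strong Exponential Time Hypothesis (SETH), there is no
$\varepsilon>0$ such that, for all $k$, \textsc{$k$-SAT} on $\nu$ variables can
be solved in time $O((2-\varepsilon)^\nu)$~\cite{IP01,IPZ01}.
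Under this hypothesis, Roditty and Vassilevska Williams~\cite{RV13} proved that
beating ratio $3/2$ on sparse graphs takes time $n^{2-o(1)}$.
Li~\cite{Li21} proved that beating $5/3$ takes time $n^{3/2-o(1)}$, which
Backurs et al.~\cite{Backurs18} had shown with edge weights.
The next step, which is the subject of this paper, is due to Bonnet.

\begin{theorem}[Bonnet~\cite{Bonnet21}]\label{thm:main}
Assume the SETH, and let $\varepsilon,\delta>0$.
No algorithm running in time $O(n^{4/3-\delta})$ approximates \textsc{Diameter}
within ratio $7/4-\varepsilon$ on undirected unweighted graphs with $n$
vertices and $\tilde O(n)$ edges.
\end{theorem}

Bonnet first builds a weighted graph, and then removes the weights, ending with
seven classes of vertices.
Dalirrooyfard, Li, and Vassilevska Williams~\cite{DLV} extended the theorem to
ratio $2-1/k$ and time $n^{k/(k-1)}$, for every $k\geqslant 2$.
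They also gave a separate proof for $k=4$~\cite[Section~3]{DLV}, which is the
simplest earlier proof that we know of.
Besides triples of vectors, their graph has two shapes of vertices, each
holding two stacks of vectors and two arrays of indices, subject to conditions
that depend on the position of a vector in a stack.
There are four rules for edges. The upper bound on the diameter treats four
kinds of pairs, and the lower bound studies the relative positions of six
marked edges along a path.
The proof below needs no stacks, no position-dependent conditions on indices,
and no distinction between kinds of pairs.

\paragraph*{The status of the hypothesis}

Refutations of the Exponential Time Hypothesis, and hence of the SETH, were
announced in October 2026 (see~\cite{MIT26}).
They would make Theorem~\ref{thm:main} vacuously true, and we make no use of
them. Like the earlier proofs, ours is an unconditional reduction from
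\textsc{4-Orthogonal Vectors}, valid in every dimension.
We state it separately as Theorem~\ref{thm:reduction}.

\paragraph*{Techniques}

Call a set of vectors \emph{safe} if it contains no orthogonal quadruple.
We observe that one can list polylogarithmically many safe sets such that, if
the whole instance is safe, every six vectors lie in one of them.
These sets replace the tuples of indices of the earlier reductions, so that
every condition in the construction becomes a membership test.
The price is a larger polylogarithmic factor in the size of the graph.

A vertex is then a pair of vectors, followed by a third vector or by a safe set.
An edge either keeps the pair, or keeps the safe set and one vector of the pair.
Our second idea is to give every vector a red and a blue copy, and to require
that the kept vector be red.
The colours dictate which vector leaves a red--blue pair first, so the graph
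needs no further layers.

The skeleton of the reduction is inherited.
Walking between two tuples by exchanging one vector at a time comes from Backurs
et al.~\cite{Backurs18}, and merging the two end layers, from Li~\cite{Li21}.
The distant vertices $(a,b,c)$ and $(d,c,b)$ are those of~\cite{Bonnet21}.
Our two kinds of edges adapt the index-switching edges of~\cite{Bonnet21} and
the coordinate and vector changes of~\cite{DLV}, where the two kinds are also
counted separately along a path.
Lemma~\ref{lem:cover} is a symmetric substitute for the lemmas on coordinate
arrays in~\cite[Section~2]{DLV}.

\paragraph*{Organization}

Section~\ref{sec:prelim} introduces \textsc{Orthogonal Vectors} and safe sets.
Section~\ref{sec:four} contains the reduction and completes the proof of
Theorem~\ref{thm:main}.
Section~\ref{sec:general}, which that proof does not need, treats every~$k$.

\section{Preliminaries}\label{sec:prelim}

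We write $[\ell]=\{1,\ldots,\ell\}$, and $a[i]$ for the entry of the vector $a$
at index $i$. A disconnected graph has infinite diameter.
(Connectivity can be tested in linear time, so our lower bounds also apply to
algorithms that require a connected input.)

A tuple of vectors of $\{0,1\}^\ell$, not necessarily distinct, is
\emph{orthogonal} if there is no index at which they are all equal to~1.
In \textsc{$k$-Orthogonal Vectors} (\textsc{$k$-OV}), the input is a list $S$ of
$N$ vectors of $\{0,1\}^\ell$, and the question is whether $S$ contains an
orthogonal $k$-tuple.
We use only one external result, due to Williams~\cite{Williams05} in
combination with the Sparsification Lemma~\cite{IPZ01}:
\emph{under the SETH, for every $k\geqslant 2$ and $\gamma>0$, \textsc{$k$-OV}
with $\ell=\lceil\log^2N\rceil$ cannot be solved in time $O(N^{k-\gamma})$.}

A subset of $S$ is \emph{safe} if it contains no orthogonal quadruple.

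\begin{lemma}\label{lem:cover}
One can compute in time $O(|S|\,\ell^{15})$ a list $\F$ of $\ell^{15}$ safe
subsets of $S$ such that, if $S$ is safe, then any six vectors of $S$ lie in a
common member of $\F$.
\end{lemma}

\begin{proof}
Let $x$ assign an index $x_Q\in[\ell]$ to each of the fifteen 4-element subsets
$Q$ of $[6]$.
Say that a vector $a$ has \emph{role} $r\in[6]$ if $a[x_Q]=1$ for every
$Q\ni r$, and let $S_x$ consist of the vectors of $S$ with at least one role.
We let $\F$ list $S_x$ for every $x$.

Given four vectors of $S_x$, pick a role for each, and a set $Q$ containing
these roles. All four vectors are equal to~1 at $x_Q$, so $S_x$ is safe.
Now let $S$ be safe and $a_1,\ldots,a_6\in S$.
For each $Q$, choose for $x_Q$ an index at which the four vectors $a_r$ with
$r\in Q$ are equal to~1. Then each $a_r$ has role $r$, and so lies in $S_x$.
\end{proof}

\section{A reduction with safe sets}\label{sec:four}

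\begin{theorem}\label{thm:reduction}
Given a list $S$ of $N$ vectors of $\{0,1\}^\ell$, one can build in
deterministic time $O(N^3\ell^{30})$ an undirected unweighted graph $G$, on at
least $N^3$ vertices, whose diameter is at most~4 if $S$ has no orthogonal
quadruple, and at least~7 otherwise.
\end{theorem}

This implies Theorem~\ref{thm:main}.
Indeed, for $\ell=\lceil\log^2N\rceil$ the graph $G$ has at least $N^3$ vertices
and total size $\tilde O(N^3)$, so it is sparse.
A $(7/4-\varepsilon)$-approximation tells diameter at most~4 from diameter at
least~7. If it ran in time $O(n^{4/3-\delta})$, we would solve \textsc{4-OV} in
time $\tilde O(N^3+N^{4-3\delta})$, contradicting the SETH.

\subsection{Construction}

Replace every vector of $S$ by a \emph{red} copy and a \emph{blue} copy,
regarded as distinct elements of~$S$.
This does not change whether $S$ is safe.
Let $\F$ be given by Lemma~\ref{lem:cover} for this doubled list.

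\paragraph*{Vertex set}

There are two kinds of vertices.
\begin{itemize}
\item $T$ consists of all $(a,b,c)$ with $a,b,c\in S$ and $a$ red.
\item $P$ consists of all $(a,b,X)$ with $X\in\F$, $a,b\in X$, and $a$ red.
\end{itemize}
In both cases, $(a,b)$ is the \emph{pair} of the vertex.
We call $X$ the \emph{label} of $(a,b,X)$. Vertices of $T$ have no label.

\paragraph*{Edge set}

There are two kinds of edges, always between distinct vertices.
\begin{itemize}
\item A \emph{switch} joins $(a,b,X)\in P$ to each $(a,b,Y)\in P$, and to each
  $(a,b,c)\in T$ with $c\in X$.
\item A \emph{pivot} joins $(a,b,X)\in P$ to $(a',b',X)\in P$ whenever
  $\{a,b\}\cap\{a',b'\}$ contains a red vector.
\end{itemize}
Thus a switch keeps the pair. A pivot keeps the label, and this label contains
the pairs of both its endpoints.

\paragraph*{Vertex and edge count}

We have $|T|=4N^3$ and $|P|\leqslant 2N^2\ell^{15}$.
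Every edge has an endpoint in $P$, and the neighbours of a vertex of $P$ can be
listed in time $O(N+\ell^{15})$.
So $G$ has $O(N^3\ell^{15}+N^2\ell^{30})$ edges, and can be built within that
time.

\subsection{Without an orthogonal quadruple, the diameter is at most 4}

Let $u$ and $v$ be any two vertices, with pairs $(a,b)$ and $(a',b')$.
At most six of their entries are vectors, and by Lemma~\ref{lem:cover} some
$X\in\F$ contains all of those. As $a$ and $a'$ are red,
\[
  u,\quad (a,b,X),\quad (a,a',X),\quad (a',b',X),\quad v
\]
is a sequence of vertices in which consecutive terms are equal or adjacent.

\subsection{With an orthogonal quadruple, the diameter is at least 7}

Let $a,b,c,d$ be orthogonal, with copies chosen so that $a,d$ are red and $b,c$
are blue. Labels are safe, so \emph{no label contains all of $a,b,c,d$}.
Let $u=(a,b,c)$ and $v=(d,c,b)$.
If $a=d$, then $u$ is isolated and we are done. So assume that $a\neq d$.

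Consider a path from $u$ to $v$, with $p$ pivots and $q$ distinct labels.
The first vertex bearing any given label is entered by a switch, and so is $v$.
Hence the path has length at least $p+q+1$, and it suffices to show that
$p+q\geqslant 6$.

The first label $X$ on the path contains $a,b,c$, hence not $d$.
The last label $Y$ contains $b,c,d$, hence not $a$.
Since $a$ is the only red vector of $(a,b)$, the pair still contains $a$ just
after the first pivot.
Symmetrically, it already contains $d$ just before the last pivot.
The final pair $(d,c)$ does not contain $a$, so $p\geqslant 2$.
\begin{itemize}
\item If $p=2$, the pair between the two pivots consists of $a$ and $d$.
  So the label of the first pivot contains $a,b,d$, and that of the second
  contains $a,c,d$. These two labels, $X$, and $Y$ each miss exactly one of
  $a,b,c,d$, a different one each time. Hence $q\geqslant 4$.
\item If $p=3$, the middle pivot goes from a pair containing $a$ to a pair
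  containing $d$. Its label is thus neither $X$ nor $Y$, and $q\geqslant 3$.
\item If $p\geqslant 4$, then $X\neq Y$ gives $q\geqslant 2$.
\end{itemize}
This proves Theorem~\ref{thm:reduction}, and with it Theorem~\ref{thm:main}.\qed

\section{Extending to every $k$}\label{sec:general}

Safe sets also give a short proof of the general lower bound.

\begin{theorem}[Dalirrooyfard, Li, and Vassilevska Williams~\cite{DLV}]
\label{thm:general}
Assume the SETH, and let $k\geqslant 2$ and $\delta>0$.
No algorithm running in time $O(n^{k/(k-1)-\delta})$ tells diameter at most $k$
from diameter at least $2k-1$ on sparse undirected unweighted graphs.
\end{theorem}

Let $S$ be an instance of \textsc{$k$-OV} with $\ell=\lceil\log^2N\rceil$.
In this section, \emph{safe} means without an orthogonal $k$-tuple, and vectors
are not coloured.
Replace the numbers $4$, $6$, $15$ by $k$, $2k-2$, $\binom{2k-2}{k}$ in the
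proof of Lemma~\ref{lem:cover}.
This gives a list $\F$ of polylogarithmically many safe sets such that, if $S$
is safe, any $2k-2$ vectors lie in one of them.
From~\cite{DLV} we borrow the plan of taking configurations of size $k$ as
vertices, with an edge for one insertion and one deletion.

\subsection{Construction}

\paragraph*{Vertex set}

A \emph{configuration} is a tree with the following data.
Some nodes, which induce a non-empty subtree, are \emph{hubs}, and each hub is
red or blue.
Every other node carries a vector of $S$, which is said to \emph{hang from} the
nearest hub.
An edge $e$ between two hubs is a \emph{link}. It carries a label $X_e\in\F$ and
a set of hubs, which it is said to \emph{guard}. We require that:
\begin{enumerate}
\item[(1)] if $e$ guards $h$, then $X_e$ contains every vector hanging from $h$;
\item[(2)] for any two distinct hubs, some link on the path between them guards
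  both.
\end{enumerate}
Any subtree containing a hub, with the inherited data, is again a configuration.
The vertices of our graph are the $k$-node configurations, up to isomorphism.

\paragraph*{Edge set}

For every $(k+1)$-node configuration $M$ with at least two hubs, and any two
leaves $x,y$ of $M$, we join $M-x$ to $M-y$, unless they are the same vertex.

\paragraph*{Vertex and edge count}

In all these configurations, at most $k-1$ nodes carry a vector.
So the graph has size $\tilde O(N^{k-1})$ and can be built within that time.
It is sparse, since the paths whose only hub is at one end already give
$N^{k-1}$ vertices.
As in Section~\ref{sec:four}, it remains to prove the two bounds on the
diameter.

\subsection{Without an orthogonal $k$-tuple, the diameter is at most $k$}

Take disjoint copies of two $k$-node configurations $W$ and $W'$, and some
$X\in\F$ containing their at most $2k-2$ vectors.
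Join a hub $h$ of $W$ to a hub $h'$ of $W'$ by a link with label $X$ that guards
all the hubs. The result is a configuration on $2k$ nodes.
List the nodes of $W$ by non-increasing distance to $h$, and then those of $W'$
by non-decreasing distance to $h'$.
Any $k$ consecutive nodes induce a subtree containing $h$ or $h'$, and any $k+1$
consecutive nodes induce a subtree containing both.
Sliding a window of $k$ nodes along the list thus gives a walk of length at most
$k$ from $W$ to $W'$.

\subsection{With an orthogonal $k$-tuple, the diameter is at least $2k-1$}

Let $a_1,\ldots,a_k$ be orthogonal.
Let $u$ be the path $r,a_1,\ldots,a_{k-1}$, where $r$ is a red hub, and let $v$
be the path $s,a_k,\ldots,a_2$, where $s$ is a blue hub.
Suppose that the vertices $u$ and $v$ are at distance $L\leqslant 2k-2$.
Then there are configurations $u=W_0,\ldots,W_L=v$ such that step $t$ adds a
leaf to $W_{t-1}$, giving a configuration $M_t$ with at least two hubs, and then
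deletes another leaf, giving $W_t$.
We regard every added node as new, so that a deleted node never returns.

Every hub of $M_t$ is adjacent to another hub.
So the nodes of $u$ can only be deleted in the order $a_{k-1},\ldots,a_1,r$, and
the symmetric statement holds for $v$ when time is reversed.
As $v$ has no red hub, $L\geqslant k$. Moreover, for
$0\leqslant t\leqslant k-1$,
\begin{equation}\tag{$*$}\label{eq:survive}
  W_t \text{ contains the path } r,a_1,\ldots,a_{k-1-t},
  \quad\text{and}\quad
  W_{L-t} \text{ contains the path } s,a_k,\ldots,a_{t+2}.
\end{equation}
Since $L-(k-1)\leqslant k-1$, both $r$ and $s$ belong to $W_{k-1}$.
By~(2), some link $e$ of $W_{k-1}$ separates them and guards both.
As $u$ and $v$ have no link, $e$ is added at some step $i\leqslant k-1$ and
deleted at some step $j\geqslant k$.
While a node coexists with $e$, it stays on the same side of $e$, and whether
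$e$ guards it does not change.

In $M_i$, the link $e$ leads to the added leaf, so all of $W_{i-1}$ is on the
side of $r$.
In $M_j$, it leads to the deleted leaf, so all of $W_j$ is on the side of $s$.
Hence all $k$ nodes of $W_{i-1}$ are deleted during steps $i,\ldots,j$.
This gives $j\geqslant i+k-1$, and so $L-j\leqslant k-1-i$.
By~\eqref{eq:survive}, the vectors $a_1,\ldots,a_{k-i}$ hang from $r$ in $M_i$,
and the vectors $a_{k-i+1},\ldots,a_k$ hang from $s$ in $M_j$.
By~(1), the safe set $X_e$ contains all of $a_1,\ldots,a_k$.
This contradiction proves Theorem~\ref{thm:general}.\qed

\end{document}
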